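\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\et}{{\em et al }}
\newcommand{\state}[2]{\par\medskip\noindent{\bf #1.} {\em #2}\par\medskip}
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}
\title{Random matrix statistics for unitary stochastic ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tanner conjectured that a fixed unitary matrix of size $N$, multiplied by
independent random phases, has random matrix statistics whenever the spectral
gap of the associated Markov chain is much larger than $1/N$. We prove that all
local eigenphase correlations converge to those of the circular orthogonal or
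unitary ensemble if no transition probability exceeds $(\gamma/\log N)^A$. Here
$A$ is an absolute constant and $\gamma$ measures the gap and, in the unitary
case, the breaking of time reversal symmetry. The phases are the only source of
randomness. The theorem covers star graphs with Fourier scattering as well as
de Bruijn graphs and expanders of polylogarithmic degree. We also show that the
conjecture is false without a further hypothesis, even when the gap stays open.
\end{abstract}

\section{Introduction}
\label{sec:intro}
Kottos and Smilansky (1997) observed that the spectra of well connected quantum
graphs fluctuate as predicted by random matrix theory (RMT). Graphs have since
been a testing ground for the conjecture of Bohigas \et (1984) on classically
chaotic systems. Tanner (2001) put the question in a particularly simple form.
One fixes an $N\times N$ unitary matrix $U$ and multiplies it by a diagonal
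matrix of independent uniform phases. The resulting {\em unitary stochastic
ensemble} (USE) has as its classical counterpart the Markov chain with transition
probabilities $|u_{xy}|^2$. Tanner conjectured that a family of USEs with a
classical limit follows one of the circular ensembles COE, CUE or CSE if the
spectral gap of the chain is at least $N^{-1+c}$ for some $c>0$. His evidence
was the diagonal approximation and numerical computation.

Support for the conjecture has come mainly from periodic orbit expansions
(Berkolaiko \et 2002) and from supersymmetry. Gnutzmann and Altland (2004, 2005)
derived the RMT two-point function for gaps much larger than $N^{-1/2}$, and
Pluha\v{r} and Weidenm\"uller (2014) extended the derivation to all correlation
functions. These calculations reduce a field theory to its zero mode without
rigorous error bounds; see Berkolaiko and Gnutzmann (2026) for a recent review.
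Maltsev and Osman (2026) proved results on mesoscopic linear statistics when the
graph or its vertex matrices are random. On the scale of the level spacing,
universality has recently been proved for related Hermitian models: random
regular graphs (He \et 2026, OpenAI 2026a) and the weakly disordered Anderson
model on such graphs (OpenAI 2026b) and on tori (Yang and Yin 2026). We know of
no proof of RMT statistics on this scale for a USE with an explicitly given $U$.

Here we give such a proof for every $U$ whose transition probabilities are small
compared with a fixed power of the gap divided by $\log N$. For the CUE, time
reversal symmetry must in addition be broken by a comparable amount. We also
construct a counterexample to the conjecture in its original form.

Several ideas are taken from earlier work. The limit is identified by the loop
equation criterion of Bourgade and Huang (2026). We estimate the resolvent by
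switching on the randomness gradually, as in von Soosten and Warzel (2019) and
Dubova and Yang (2024). The closest arguments are those of OpenAI (2026c) and
Yang and Yin (2026), who follow entrywise products of resolvents, and the square
of such a product, along a Brownian flow of a diagonal potential. The principle
that diagonal disorder acts like a Gaussian matrix once the eigenvectors are
Gaussian is used by OpenAI (2026b) and Yang and Yin (2026). Our setting has no
small coupling constant and no free dynamics to expand around. We use instead a
jump flow under which the resolvent is an exact martingale, and we obtain the
fourth moments of the eigenvectors from a contraction over spectral scales.

Section \ref{sec:use} introduces the ensembles and the classical parameters. The
main theorem is stated and proved in section \ref{sec:stat}. Section
\ref{sec:models} treats model systems, including the counterexample.

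\section{Unitary stochastic ensembles and their transition matrices}
\label{sec:use}
\subsection{Classical parameters}
The USE of a unitary matrix $U=(u_{xy})$ consists of the matrices
\[
W=DU,\qquad D=\diag(e^{\ii\varphi_1},\ldots,e^{\ii\varphi_N}),
\]
with independent uniform phases. Tanner multiplies by phases on both sides,
which gives the same eigenvalue distribution. We write $\E$ for the ensemble
average. It equals the average over the wavenumber $k$ if $\varphi_x=kl_x$ with
rationally independent lengths $l_x$.

Let $\circ$ be the entrywise product, a bar entrywise conjugation, a star the
adjoint and $\|\cdot\|$ the operator norm. Let $\Pi$ project onto the constant
vectors and put $\Pi^\perp=1-\Pi$. The transition matrix, the matrix pairing a
step with its reverse, and the largest transition probability are
\[
T=U\circ\bar U=(t_{xy}),\qquad \widetilde T=U\circ U^*,\qquad \mu=\max t_{xy}\ge 1/N .
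\]
We say that $U$ has {\em class $\beta$ and gap $\gamma\in(0,1]$} if
\begin{equation}\label{gap}
\|(1-\zeta(T-\Pi))^{-1}\|\le 1/\gamma\qquad\mbox{for all } |\zeta|\le1
\end{equation}
and
\begin{equation}\label{class}
U=U^T\quad(\beta=1)\qquad\mbox{or}\qquad\|\widetilde T\|\le1-\gamma\quad(\beta=2).
\end{equation}
If $T$ is normal, as it is for $\beta=1$, the best constant in (\ref{gap}) is
$\gamma=1-e^{-\Delta}$, where $\Delta$ is Tanner's spectral gap. In general
(\ref{gap}) holds with $1/\gamma=\sum_{n\ge0}\|(T-\Pi)^n\|$.

\subsection{Levels, resolvents and the form factor}
The {\em levels} $x_a$ are all real numbers, counted with multiplicity, for which
$e^{-2\ii x_a/N}$ is an eigenvalue of $W$. They form a stationary point process
with mean spacing $\pi$. For the COE and CUE this process tends to
${\rm Sine}_1$ and ${\rm Sine}_2$. The form factor is
$K(n/N)=N^{-1}\E|\Tr W^n|^2$, and $K_\beta$ denotes its RMT limit (Mehta 1991).
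For $|z|<1$ put
\[
G_z=(1-zW)^{-1},\qquad F_z=2G_z-1,\qquad
H_z=G_z+G_z^*-1=(1-|z|^2)G_z^*G_z .
\]
Thus $H_z>0$ is the Poisson kernel of $W$. For $w\in\C\setminus\R$ we use the same
formula for $F_z$ with $z=e^{2\ii w/N}$ and put
\[
\Xi(w)=\ii F_z,\qquad s(w)=\frac1N\Tr\Xi(w)=\frac1N\sum_{a=1}^N\cot\frac{x_a-w}{N}.
\]
This is a Nevanlinna function whose measure is $\sum_a\delta_{x_a}$.

When all phases but $\varphi_x$ are fixed, the rank one resolvent formula gives
\begin{equation}\label{rankone}
(G_z)_{xx}=\frac1{1-be^{\ii\varphi_x}},\qquad
(G_z)_{xy}=\frac{c_y\,e^{\ii\varphi_x}}{1-be^{\ii\varphi_x}}\quad(y\ne x).
\end{equation}
Here $|b|<1$, because $G_z$ stays finite when $e^{\ii\varphi_x}$ is replaced by any
point of the closed unit disc.

\state{Lemma 1}{Every moment of the number of levels in a unit interval is bounded
uniformly in $N$ and $U$. The same holds for $|s(w)|$, uniformly for $w$ in
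compact subsets of $\C\setminus\R$.}

\noindent{\em Proof.} We follow Combes \et (2009). Let $n$ count the eigenvalues
in an arc $I$. By (\ref{rankone}), the average of $(H_z)_{xx}$ over $\varphi_x$ is
$1$, so that of $1_I(W)_{xx}$ is $|I|/2\pi$. Resampling $\varphi_x$ changes $n$ by
at most one, by interlacing. Hence
\[
\E n^{p+1}=\sum_x\E\,[1_I(W)_{xx}\,n^p]\le\frac{N|I|}{2\pi}\,\E(n+1)^p ,
\]
and the first claim follows by induction. It bounds the moments of
${\rm Im}\,s(w)$, which equals $\re\Tr F_z/N$. The function $\Tr F_z/N$ is
holomorphic in the disc and equals $1$ at the origin. M.~Riesz's theorem on
conjugate functions bounds its $L^p$ norm on a circle by that of its real part.
Since the ensemble is rotation invariant, taking expectations gives the second
claim.\done

\section{Spectral statistics for unitary stochastic ensembles}
\label{sec:stat}
\subsection{A random matrix theorem}
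\state{Theorem 1}{There is an absolute constant $A$ with the following property.
Fix $\beta\in\{1,2\}$ and consider unitary matrices of size $N\to\infty$, of class
$\beta$ and gap $\gamma=\gamma_N$, such that
\begin{equation}\label{hyp}
\max_{x,y}t_{xy}\le(\gamma/\log N)^A .
\end{equation}
Then the levels converge in distribution to ${\rm Sine}_\beta$. All their
correlation functions converge weakly to the COE $(\beta=1)$ or CUE $(\beta=2)$
limits, and for $f\in C_c^\infty(0,\infty)$
\begin{equation}\label{form}
\frac1N\sum_{n\ge1}f(n/N)K(n/N)\longrightarrow\int_0^\infty f(\tau)K_\beta(\tau)\,d\tau .
\end{equation}}

No classical limit is assumed, and (\ref{form}) is not restricted to small $\tau$.
The proof has three parts. We first control the resolvent down to windows
containing $(\gamma^{-1}\log N)^{140}$ levels. We then show that individual
eigenvectors have Gaussian fourth moments. This turns an integration by parts in
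the phases into the loop equations of RMT.

Throughout, $N$ is large and $C$ denotes absolute constants. An event holds
{\em with overwhelming probability} if it fails with probability $O(N^{-p})$ for
every $p$, uniformly in the parameters. For $0<\eta\le1$ we put
\[
\ell=\log N,\quad L=\ell/\gamma,\quad r=\sqrt{1-\eta},\quad m=N\eta,\quad
\Lambda=L^{20}\sqrt{\mu+1/m},\quad \delta=L\eta+L^3\Lambda .
\]

\subsection{The resolvent on small scales}
\label{sub:local}
\state{Proposition 2}{Let $U$ have class $\beta$ and gap $\gamma$, and let
$\mu\le L^{-140}$ and $m\ge L^{140}$. With overwhelming probability, for all
$|z|,|z'|\le r$,
\begin{equation}\label{local}
\max_{x,y}|(G_z-1)_{xy}|\le2\Lambda,\qquad
\|\Pi^\perp(H_z\circ\bar H_{z'})\Pi^\perp\|\le C\delta/\eta .
\end{equation}
If $\beta=2$, then also $\|H_z\circ H_{z'}\|\le C\delta/\eta$.}

The rest of this subsection is the proof. Note that $\Lambda\le2L^{-50}$.

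\paragraph{The flow.}
Let $\eta=e^{-t}$, where $t$ runs from $0$ until $m=L^{140}$. In particular
$t\le\ell$, and $\Lambda$ increases with $t$. Start $N$ independent planar Brownian
motions at the origin. Let $d_k(t)$ be the point at which the $k$-th motion first
leaves the closed disc of radius $r$, and put $D_t=\diag(d_k(t))$. Then $D_t$ is
distributed as $rD$, and holomorphic functions of $D_t$ are martingales. The angle
of $d_k$ is a Cauchy process in the variable $\log r$ (Spitzer 1958). So $d_k$ is a
purely discontinuous martingale, with jumps $h=d_k(e^{\ii\theta}-1)$ of intensity
$d\nu=\eta\,d\theta/(2\pi r^2\theta^2)$, $\theta\in\R$. Direct integration gives
\begin{equation}\label{nu}
\int|h|^2d\nu=\eta,\qquad\int h^n d\nu=0\quad(n\ge2).
\end{equation}

Fix $|z|=|z'|=1$ and put $\zeta=z\bar z'$, $R=(U^*-zD_t)^{-1}$ and
$R'=(U^*-z'D_t)^{-1}$. Then $R$ is a martingale with $R(0)=U$ and
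$\|R\|\le2/\eta$. It is related to the resolvent by
$(1-zD_tU)^{-1}=1+zD_tR$. A jump of $d_k$ changes $R_{xy}$ by
\begin{equation}\label{jump}
\omega R_{xk}R_{ky},\qquad \omega=\frac{zh}{1-zhR_{kk}} .
\end{equation}
From $RU^*=1+zRD_t$ and $U^*R=1+zD_tR$ we obtain the Ward identities
\begin{equation}\label{ward}
(1-\zeta r^2)RR'^*=1+zRD_t+(z'R'D_t)^*,\qquad
\eta R^*R=1+zD_tR+(zD_tR)^* .
\end{equation}

We stop the flow as soon as an entry of $R$ or $R'$ exceeds $\Lambda$ in modulus.
Until then all row and column sums of $\eta|R_{xy}|^2$ are $1+O(\Lambda)$, by
(\ref{ward}). Moreover $|\omega|\le2|h|$, and (\ref{nu}) gives
\begin{equation}\label{omega}
\int\omega\bar\omega'\,d\nu=\zeta\eta g_k,\quad g_k=1+O(\Lambda),\qquad
\int\omega^2d\nu=0 .
\end{equation}
We write $g=\diag(g_k)$.

\paragraph{A martingale inequality.}
Let $M$ be a purely discontinuous matrix martingale of size at most $N$, with
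$M(0)=0$ and jumps $J$. Call $\|\sum_k\int JJ^*d\nu\|+\|\sum_k\int J^*Jd\nu\|$ its
{\em variance rate}. If $\|J\|\le\sigma$ and the time integral of the variance rate
is at most $\sigma^2$, then with overwhelming probability
\begin{equation}\label{mart}
\sup\|M\|\le\sigma\ell^2 .
\end{equation}
This is the argument of Ahlswede and Winter (2002). Take $\sigma=1$ and replace $M$
by its Hermitian dilation. The Golden--Thompson inequality gives
$\Tr e^{M+J}\le\Tr[e^M(1+J+J^2)]$. By It\^o's formula, $\Tr e^M$ divided by the
exponential of the integrated variance rate is a supermartingale. Hence
(\ref{mart}) fails with probability at most $2Ne^{1-\ell^2}$.

We apply (\ref{mart}) to stopped martingales up to each integer time. Since
$\Lambda$ and $\eta$ change by bounded factors in unit time, the bounds below hold
for all $t$ at once, including the stopping time.

\paragraph{Entrywise products.}
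Let $X=\eta R\circ\hat R$, where $\hat R$ is one of $\bar R'$, $R'^*$, $R'$, $R'^T$.
We claim that with overwhelming probability, up to the stopping time,
\begin{equation}\label{had}
\|\Pi^\perp X\Pi^\perp\|\le C\delta\quad(\hat R=\bar R'),\qquad
\|X\|\le C\delta\quad(\hat R=R',\ R'^T,\mbox{ and } R'^*\mbox{ if }\beta=2).
\end{equation}
By (\ref{jump}), a jump of $R\circ\hat R$ is a sum of two terms
$O(|h|)\diag(a)B\diag(b)$. Here $\|B\|\le2/\eta$, and $a,b$ are the $k$-th row and
column of $R$ or $R'$ before the jump, possibly conjugated. Their entries are at
most $\Lambda$, and $\sum_k|a_x|^2,\sum_k|b_x|^2\le2/\eta$ for each $x$. The
martingale part $M$ of $X$ therefore has jumps and variance rate at most
$C\Lambda^2$. By (\ref{mart}), $\|M\|\le C\ell^3\Lambda$.

If $\hat R=R'$ or $R'^T$, then $R\circ\hat R$ is a martingale. So $dX=-Xdt+dM$ and
$\|X\|\le\eta+C\ell^3\Lambda$. In the other two cases (\ref{omega}) gives
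\[
dX=(\zeta XgX-X)\,dt+dM ,
\]
and $\|X\|\le1+C\Lambda$ by the Schur test. If $\hat R=\bar R'$, all row sums of $X$
equal $\eta/(1-\zeta r^2)+O(\Lambda)$ by (\ref{ward}), so
$\|\Pi^\perp X\Pi\|\le C\Lambda$. In this case put $Z=\Pi^\perp X\Pi^\perp$ and
project $M$ likewise. If $\hat R=R'^*$ and $\beta=2$, put $Z=X$. In both cases
\[
dZ=(\zeta Z^2-Z+O(\Lambda))\,dt+dM ,
\]
with initial value $Z_0=T-\Pi$ or $Z_0=\widetilde T$. Without error and noise the
solution is
\[
Z_{cl}=\eta Z_0(1-\zeta r^2Z_0)^{-1},\qquad\|Z_{cl}\|\le\min(1,\eta/\gamma),
\]
where we used (\ref{gap}) and (\ref{class}). Put $Y=Z-Z_{cl}-M$. As long as
$\|Y\|\le1/4$,
\[
\frac{d}{dt}\|Y\|\le\Big(2\|Z_{cl}\|-\frac12\Big)\|Y\|+C\ell^3\Lambda .
\]
Since $\int\|Z_{cl}\|dt\le1+\log(1/\gamma)$, Gronwall's inequality gives
$\|Y\|\le C\gamma^{-2}\ell^3\Lambda\le CL^3\Lambda$. The continuous function $\|Y\|$
thus never reaches $1/4$, and (\ref{had}) follows.

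\paragraph{Individual entries.}
Take $z'=z$ and put
\[
V=R\circ\bar R,\qquad P=\eta V,\qquad Q=\eta R\circ R^*,\qquad S=V^2 .
\]
By (\ref{had}) and (\ref{ward}), $\|P-\Pi\|\le C\delta$. If $\beta=1$ then $Q=P$, and
if $\beta=2$ then $\|Q\|\le C\delta$. The variance rate of $R_{xy}$ is at most
$C\eta S_{xy}$. The Ward identity alone gives $S_{xy}\le2\Lambda^2/\eta$, and we
need to improve on this by a power of $L$.

A jump of $d_k$ changes $V$ by the matrix $J$ with entries
\[
J_{xj}=2\re(\omega R_{xk}R_{kj}\bar R_{xj})+|\omega R_{xk}R_{kj}|^2 ,
\]
and it changes $S$ by $JV+VJ+J^2$. With $B=R\diag(V_{\cdot y})R^*$ we have
\[
(JV+J^2)_{xy}=2\re(\omega R_{xk}B_{kx})+O(|\omega R_{xk}|\Lambda^3/\eta).
\]
Here $|B_{kx}|\le C\Lambda^2/\eta$ and $\sum_k|B_{kx}|^2\le C\Lambda^4/\eta^3$. The
term $VJ$ is the same with rows and columns exchanged. So the martingale part of
$S_{xy}$ has jumps at most $C\Lambda^3/\eta$ and variance rate at most
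$C\Lambda^6/\eta^2$. By (\ref{mart}) it is $O(\ell^3\Lambda^3/\eta)$.

The drift of $S$ is $\eta(VgV^2+V^2gV)+\sum_k\int J^2d\nu$. Put
$f_k=R_{xk}\bar R_{ky}$, so that $\|f\|^2=S_{xy}$. By (\ref{omega}) the drift of
$S_{xy}$ equals
\begin{equation}\label{drift}
2(VPV)_{xy}+2\re\sum_{k,j}f_kQ_{kj}\bar f_j+O(\Lambda^3/\eta).
\end{equation}
In the terms of order three and four in $\omega$ we have summed two squared entries
of $R$ over $j$ and $k$ by (\ref{ward}), and bounded the other entries by $\Lambda$.

We estimate (\ref{drift}) in two ways. First, $VPV=PS$ and $\|Q\|\le1+C\Lambda$, so
the drift is at most $4\max S+C\Lambda^3/\eta$. Initially $\max S\le\mu$. For
$\eta\ge L^{-8}$, Gronwall's inequality gives
\[
\max S\le L^{32}(\mu+C\ell^3\Lambda^3/\eta)\le CL^{-8}\Lambda^2/\eta .
\]
Second, for $\eta\le L^{-8}$ we have $\delta\le2L^{-7}$. We split off $\Pi$ from $P$,
and also from $Q$ if $\beta=1$. This part contributes at most $C/(N\eta^2)$. The
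vector $f$ and the rows and columns of $V$ have squared norm at most
$2\Lambda^2/\eta$, so the rest contributes at most $C\delta\Lambda^2/\eta$.
Integrating, we find at all times up to stopping
\[
\max S\le CL^{-7}\Lambda^2/\eta .
\]

Now stop also when $\max S>L^{-6}\Lambda^2/\eta$. Then (\ref{mart}) applies to
$R_{xy}-u_{xy}$ with $\sigma=CL^{-5/2}\Lambda$ and gives
$|R_{xy}|\le\sqrt\mu+CL^{-1/2}\Lambda\le\Lambda/2$. With overwhelming probability the
flow is therefore never stopped.

The entry bound and (\ref{had}) extend to all $|z|=|z'|=1$ by a net of mesh
$N^{-10}$, and to $|z|,|z'|\le1$ by the maximum principle. Finally insert
$H=1+zD_tR+(zD_tR)^*$ into $H\circ\bar H'$ and $H\circ H'$. Terms containing the
identity are bounded diagonal matrices. The term $\zeta r^2R\circ\bar R'$ and its
adjoint occur only in $H\circ\bar H'$, and $R\circ R'^*$ occurs only in $H\circ H'$.
Each remaining term is $R\circ R'$ or $R\circ R'^T$, up to adjoints and bounded
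diagonal factors. Proposition 2 now follows from (\ref{had}).\done

\subsection{Fourth moments of the eigenvectors}
\label{sub:four}
For functions $B,B'$ of $W$ put
\[
\kappa(B,B')=\frac1N\sum_kB_{kk}B'_{kk}
-\frac1{N^2}\Big(\Tr B\,\Tr B'+\frac2\beta\Tr BB'\Big).
\]
This measures the failure of Wick's rule for the eigenvector components.

\state{Proposition 3}{If (\ref{hyp}) holds with a sufficiently large absolute
constant $A$, then $\E|\kappa(\Xi(w),\Xi(w'))|^2\to0$, uniformly for $w,w'$ in
compact subsets of $\C\setminus\R$.}

From here to the end of section \ref{sec:stat} we replace $W$ by
$D^{1/2}UD^{1/2}$. This diagonal conjugation affects neither $\kappa$ nor
Proposition 2, and none of the scalar quantities below depends on the choice of
square roots. For $\beta=1$ the matrix $W$ is now symmetric, so $H_z$ is real and
the eigenvectors can be chosen real. Write $\partial_k=\partial/\partial\varphi_k$,
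$\nabla^2=\sum_k\partial_k^2$ and $E_k=e_ke_k^*$. Differentiation gives
\begin{align}
\partial_kF&=\tfrac\ii2(FE_kF-E_k)=\ii\,[\,GE_k(G-1)+(G-1)E_kG\,],\label{dF}\\
\nabla^2F+z\partial_zF&=-\tfrac12\sum_k(F_{kk}-1)FE_kF+\tfrac12(F-1),\label{LF}
\end{align}
where we used $z\partial_zF=(F^2-1)/2$.

Let $a\ge140$ be a constant to be chosen, and put
\[
m_1=L^a,\qquad m_0=m_1^{20},\qquad \eta_i=m_i/N,\qquad A=40a .
\]
Then $1/N\le\mu\le m_0^{-2}$. The sign $\lesssim$ hides a factor $L^C$ with $C$
independent of $a$. For $m_1\le m\le m_0$ we have
$\eta,\Lambda,\delta\lesssim m^{-1/2}$ and $m^2\le N$.

\paragraph{A quartic form.}
Let $\cal E$ be $\R^N$ if $\beta=1$, and $\C^N$ regarded as a real Euclidean space if
$\beta=2$. Let $q$ be the symmetric four-linear form on $\cal E$ with
\[
q(\psi,\psi,\psi,\psi)=N\sum_x|\psi_x|^4-(1+2/\beta)\|\psi\|^4 .
\]
We extend it multilinearly to the complexification of $\cal E$, which is $\C^N$ or
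$\C^N\oplus\overline{\C^N}$. A Hermitian matrix, real if $\beta=1$, is a symmetric
operator on $\cal E$ and hence a two-tensor. Under the complex linear extension of
this identification, $uv^*$ becomes $u\otimes\bar v$ if $\beta=1$ and
$u\otimes\bar v+\bar v\otimes u$ if $\beta=2$.

We write $q(\Sigma,\cdot,\cdot)$ for the contraction of two arguments with $\Sigma$.
A norm with subscripts $\Sigma_1,\Sigma_2,\ldots\ge0$ is the Hilbert--Schmidt norm
after $\Sigma_i^{1/2}$ has been inserted in the $i$-th free argument. Its square is
linear and increasing in each $\Sigma_i$. For $\Sigma_i=H_{z_i}/N$ put
\[
X_0=\|q\|^2_{\Sigma_1,\Sigma_2,\Sigma_3,\Sigma_4},\qquad
X_1=\|q(\Sigma_1,\cdot,\cdot)\|^2_{\Sigma_2,\Sigma_3},\qquad
X_2=q(\Sigma_1,\Sigma_2)^2 .
\]
Each $X_j$ consists of two copies of $q$ contracted along four {\em lines} $\Sigma$.
A line either {\em joins} the two copies or is a {\em loop} on one of them. Define
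\[
\Theta_j(\eta)=N^{-10}+\sup_{|z_i|\le r}\E X_j .
\]
The term $N^{-10}$ absorbs the event on which Proposition 2 fails, since all our
quantities are bounded by $N^C$. Clearly $\Theta_j$ decreases with $\eta$. The
supremum is attained at $|z_i|=r$, because $H_z$ is harmonic in $z$ and $X_j$ is
convex in each $\Sigma_i$.

Written out in coordinates, $X_0$ and $X_1$ are bounded combinations of averages,
over at most four independent indices, of products of four entries of the
$H_{z_i}$ or their conjugates. These entries are $\delta_{xy}+O(\Lambda)$, and a
joining line carries two independent indices. So $X_0$ and $X_1$ are $O(\Lambda)$.
Also $q(\Sigma_1,\Sigma_2)$ is a constant multiple of
$\kappa(H_{z_1},H_{z_2})=O(\Lambda)$. Hence
\begin{equation}\label{apriori}
\Theta_j(\eta)\le C\Lambda\qquad(m\ge L^{140}).
\end{equation}
To resolve single eigenvectors we need roughly $\Theta_0\ll m^{-6}$. We obtain this
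by showing that the $\Theta_j$ hardly grow as $m$ decreases from $m_0$.

\paragraph{Columns of the resolvent.}
Let $m_1\le m\le m_0$. A {\em column family} is a family
$v_k=\sqrt\eta\,Be_k$, $k=1,\ldots,N$, or its complex conjugate, where $|z|=r$ and
$B$ is $G_z$, $G_z-1$ or the adjoint of either. We write $\langle\cdot\rangle$ for
the mean over $k$. Since $\langle v_kv_k^*\rangle\le H_z/N$, the mean square over a
column in a single argument is bounded by the square norm with a line in that
argument. For several arguments we claim that
\begin{align}
\E\langle\|q(v_k,v_k',\cdot,\cdot)\|^2_{\Sigma,\Sigma'}\rangle
&\lesssim\alpha_0:=m^{1/2}\Theta_0+\Theta_1,\label{c1}\\
\E\langle|q(\Sigma,v_k,v_k')|^2\rangle
&\lesssim\alpha_1:=m^{1/2}\Theta_1+\Theta_2,\label{c2}\\
\E\langle\|q(v_k,v_k',v_k'',\cdot)\|^2_{\Sigma}\rangle&\lesssim m\alpha_0,\label{c3}\\
\E|\langle q(v_k,v_k',v_k'',v_k''')\rangle|^2&\lesssim m^2\Theta_0 .\label{c4}
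\end{align}
Here the $\Theta_j$ are evaluated at $\eta/4$, and $\Sigma,\Sigma'$ are lines with
$|z|\le r$.

To prove this, let $H^\sharp_z=\sum_jH_{z_j}$, where $z_j$ has the same argument as
$z$ and $1-|z_j|^2=2^j\eta\le1$, $j\ge0$. There are at most $C\ell$ terms. Summing
the Poisson kernels shows that $H_z^\sharp\ge|G_z|/C$. Therefore
\[
\Omega:=|G_z|^2(NH_z^\sharp)^{-1}\le CH_z^\sharp/N ,
\]
and a subscript $\Omega$ costs at most $C\ell$ lines. Write $v_k=\Omega^{1/2}y_k$.
The Gram matrix of the $y_k$ is $mH_z^\sharp$, up to conjugation and a possible
factor $r^2$. By (\ref{local}), the diagonal entries of $H^\sharp_z$ are
$\lesssim1$ and the others are $\lesssim m^{-1/2}$.

It follows that
$\|\langle y_k\otimes y'_k\otimes y''_k\otimes y'''_k\rangle\|^2
\lesssim m^4(N^{-1}+m^{-2})\lesssim m^2$, which gives (\ref{c4}) by the
Cauchy--Schwarz inequality. Likewise (\ref{c3}) follows from (\ref{c1}) and
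$\|y_k''\|^2\lesssim m$.

For (\ref{c1}) and (\ref{c2}), let $b$ be a bilinear map into a Hilbert space and
let $\Gamma$ be the Gram matrix of the vectors $y_k\otimes y_k'$. Then
\begin{equation}\label{gram}
\langle\|b(v_k,v_k')\|^2\rangle\le\|\langle b(v_k,v_k')\rangle\|^2
+N^{-1}\|\Pi^\perp\Gamma\Pi^\perp\|\,\|b\|^2_{\Omega,\Omega'} .
\end{equation}
The inequality also holds with the first term and the projections both omitted. We
use that version when $\beta=2$ and both or neither of the families are conjugated.
In every case $\Gamma$ is, up to a factor at most one, $m^2$ times an entrywise
product of two matrices $H^\sharp$ or their conjugates. By Proposition 2 the
coefficient of $\|b\|^2_{\Omega,\Omega'}$ is $\lesssim m\delta\lesssim m^{1/2}$. This
gives the first terms in (\ref{c1}) and (\ref{c2}).

Whenever the mean in (\ref{gram}) is present, it is the contraction of $b$ with a
constant multiple of $\eta BB'^*/N$, where $B,B'$ are as in the definition of a
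column family. Now $BB'^*$ is a rational function of $W$. This function is
holomorphic between the circles of radius $(1-\eta/2)^{\pm1/2}$, and has $L^1$ norm
at most $C/\eta$ on them. By Cauchy's formula $\eta BB'^*$ is a combination of
$G_u$ and $G_u^*-1$, $|u|^2=1-\eta/2$, with deterministic coefficients of total mass
at most $C$. In turn $G_u$ is the average of $(1-u/u')^{-1}H_{u'}$ over the circle
$|u'|^2=1-\eta/4$, and $1$ is the average of $H_{u'}$. The mean is thus a
combination of loops at scale $\eta/4$ of total mass at most $C\ell$. Minkowski's
inequality gives the second terms in (\ref{c1}) and (\ref{c2}).

\paragraph{Change of scale.}
Let all $|z_i|=r$ and vary $r$, keeping the arguments of the $z_i$ fixed.
Integration over the phases gives $\E\nabla^2X_j=0$. Therefore
$r\partial_r\E X_j=\E(\nabla^2+r\partial_r)X_j$, and we expand the right side by the
product rule. By (\ref{dF}), $\partial_k\Sigma$ is $1/m$ times a bounded combination
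of tensors $v_k\otimes v_k'$. In (\ref{LF}) we write $F=G+(G-1)$. We find that
$\eta\partial_\eta\E X_j$ is a bounded combination of expectations of $X_j$ with the
following modifications:
\begin{itemize}
\item[(i)] two lines are replaced by $v_k\otimes v_k'$ and $v_k''\otimes v_k'''$, and
the result is averaged over $k$ and divided by $m$;
\item[(ii)] one line is replaced by $\langle(F_{kk}-1)\,v_k\otimes v_k'\rangle$, where
$|F_{kk}-1|\lesssim m^{-1/2}$;
\item[(iii)] one line is replaced by $\eta(H_z-H_0)/N$.
\end{itemize}
Terms (iii), and terms (ii) on a joining line, are $\lesssim m^{-1/2}\Theta_j$. All
others are bounded by the Cauchy--Schwarz inequality and (\ref{c1})--(\ref{c4}), as
follows.
\[
\begin{array}{lll}
X_0:&\mbox{(i), two joining lines}&\alpha_0/m\\[2pt]
X_1:&\mbox{(i), two loops}&\alpha_0/m\\
&\mbox{(i), two joining lines}&\alpha_1/m\\
&\mbox{(i), a loop and a joining line; (ii), a loop}&(\Theta_1\alpha_0/m)^{1/2}\\[2pt]
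X_2:&\mbox{(i), loops on different copies}&\alpha_1/m\\
&\mbox{(i), loops on the same copy}&(\Theta_0\Theta_2)^{1/2}\\
&\mbox{(ii), a loop}&(\Theta_2\alpha_1/m)^{1/2}
\end{array}
\]
Put $\Theta=\Theta_0+\Theta_1+m_1^{-1/2}\Theta_2$. Then $\alpha_0/m$ and $\alpha_1/m$
are at most $m_1^{-1/2}\Theta$. Every entry of the table is at most
$m_1^{-1/4}\Theta$, once those for $X_2$ are multiplied by $m_1^{-1/2}$. Integrating
from $\eta$ to $\eta_0$ and using monotonicity, we obtain
\[
\Theta(\eta)\le\Theta(\eta_0)+L^Cm_1^{-1/4}\,\Theta(\eta/4),\qquad\eta_1\le\eta\le\eta_0 .
\]
Fix $a$ so that $L^C\le m_1^{1/8}$, and iterate $64$ times. By (\ref{apriori}),
$\Theta(\eta_0)\le CL^{20}m_1^{-10}$ and $\Theta(\eta_1)\le C$. Hence
\begin{equation}\label{small}
\Theta_0(\eta)\le Cm_1^{-8}\qquad\mbox{at}\quad\eta=4^{64}\eta_1 .
\end{equation}

\paragraph{Individual eigenvectors.}
Let $\psi_1,\ldots,\psi_N\in\cal E$ be an orthonormal eigenbasis of $W$, and let
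$B_i,B_i'$ be the eigenvalues of $B,B'$. Then
\[
\kappa(B,B')=\frac1{N^2}\sum_{i,j}B_iB'_j\kappa_{ij},\qquad
\kappa_{ij}=N\sum_x|\psi_i(x)\psi_j(x)|^2-1-\frac2\beta\delta_{ij} .
\]
By polarisation $\kappa_{ij}=q(\psi_i,\psi_i,\psi_j,\psi_j)$ if $\beta=1$ or $i=j$.
Otherwise
\[
\kappa_{ij}=\tfrac34\,[\,q(\psi_i,\psi_i,\psi_j,\psi_j)
+q(\psi_i,\psi_i,\ii\psi_j,\ii\psi_j)\,],
\]
where $\ii\psi_j$ is regarded as a vector of $\cal E$.

Take $\eta$ as in (\ref{small}) and divide the circle into arcs $I_n$ of length
comparable to $\eta$, numbered in both directions from the point $1$. On each arc
some line $H_z/N$ with $|z|=r$ is at least $1/Cm$. By (\ref{local}) an arc therefore
contains at most $Cm$ eigenvalues. Also, the sum of $\kappa_{ij}^2$ over a pair of
arcs is at most $Cm^4X_0$ for suitable $z_1,\ldots,z_4$. For $w$ in a fixed compact
set, the eigenvalues of $\Xi(w)/N$ belonging to $I_n$ are $O(1/(1+|n|))$. The
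Cauchy--Schwarz inequality on each pair of arcs gives
\[
\big(\E|\kappa(\Xi(w),\Xi(w'))|^2\big)^{1/2}
=O\big(\ell^2m^3\,\Theta_0(\eta)^{1/2}\big)=O(\ell^2/m_1).
\]
This proves Proposition 3.\done

\subsection{The loop equations}
For $w_1,\ldots,w_n\in\C\setminus\R$ put $Y=\prod_js(w_j)$ and
$Y_j=\prod_{i\ne j}s(w_i)$. We use the following case of Theorem 1.9 of Bourgade
and Huang (2026).

\medskip\noindent{\em Let $\beta>0$ be rational. Let $s=s_N$ be random Nevanlinna
functions whose values have finite moments of all orders and whose measures are
locally finite sums of unit point masses. Suppose that for every $n\ge0$, uniformly
for $w,w_1,\ldots,w_n$ in compact subsets of $\C\setminus\R$,
\begin{equation}\label{loop}
\E\Big[\Big(1+s(w)^2+\frac{2-\beta}{\beta}s'(w)\Big)Y
+\frac2\beta\sum_jY_j\,\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}\Big]\longrightarrow0 .
\end{equation}
Then these measures converge in distribution, in the vague topology, to
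${\rm Sine}_\beta$ with intensity $1/\pi$.}\medskip

\noindent{\em Proof of Theorem 1.} We have $\Xi'=(1+\Xi^2)/N$. Equation (\ref{dF})
gives $\partial_k\Xi_{kk}=(1+\Xi_{kk}^2)/2$ and $\partial_ks=\Xi'_{kk}/2$. Put
$\Phi(w,w')=N^{-1}\sum_k\Xi(w)_{kk}\Xi(w')_{kk}$. The identity
$\sum_k\E\,\partial_k[\Xi(w)_{kk}Y]=0$ then reads
\begin{equation}\label{exact}
\E\Big[(1+\Phi(w,w))Y+\sum_jY_j\,\partial_{w_j}\Phi(w,w_j)\Big]=0 .
\end{equation}
The addition formula for the cotangent gives
\[
\frac1{N^2}\Tr\Xi(w)\Xi(w')=\frac{s(w)-s(w')}{N}\cot\frac{w-w'}N-\frac1N .
\]
By Proposition 3 and Lemma 1 it follows that
\[
\Phi(w,w')-s(w)s(w')-\frac2\beta\,\frac{s(w)-s(w')}{w-w'}\longrightarrow0
\]
in mean square, locally uniformly. By Cauchy's formula the same is true of the
derivative in $w'$. Lemma 1 bounds $Y$ and $Y_j$ in mean square, so we may
substitute into (\ref{exact}). Stationarity of the levels gives
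\[
\E\sum_js(w)s'(w_j)Y_j=-\E\,s'(w)Y ,
\]
and (\ref{loop}) results. The levels therefore converge to ${\rm Sine}_\beta$.

Lemma 1 supplies uniform integrability and controls the tails. So all joint moments
of sums $\sum_af(x_a)$ converge, for continuous $f=O(x^{-2})$. This gives the
correlation functions. By Poisson summation the left side of (\ref{form}) is the
covariance of two such sums, which gives (\ref{form}).\done

\section{Model systems}
\label{sec:models}
\subsection{Ensembles with random matrix statistics}
\paragraph{Uniformly connected star graphs.}
If $t_{xy}=1/N$, then (\ref{gap}) holds with $\gamma=1$, and (\ref{hyp}) holds for
large $N$. Every symmetric unitary matrix with entries of equal modulus therefore
generates COE statistics. In particular this is true for the Fourier matrix
$u_{xy}=N^{-1/2}e^{2\pi\ii xy/N}$, for which Tanner (2001) observed it numerically.
With rationally independent lengths, this is a statement about the wavenumber
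average of the eigenphase statistics of a deterministic sequence of graphs. More
generally, if $U$ is symmetric and $\mu\le N^{-c}$, the gap may close like
$N^{-c/2A}$.

\paragraph{De Bruijn graphs.}
Let the indices be words of length $k\ge2$ in $b$ letters, so that $N=b^k$. Put
$u_{xy}=b^{-1/2}e^{2\pi\ii x_1y_k/b}$ if $y=(x_2,\ldots,x_k,y_k)$, and $u_{xy}=0$
otherwise. The chain describes the Bernoulli shift and $T^k=\Pi$. The Hermitian
matrix $\widetilde T$ has at most one nonzero entry in each row, so
$\|\widetilde T\|\le1/b$. Thus $U$ has class $2$ and gap $1/k$, and the statistics
are those of the CUE if $b\ge(\log N)^{2A}$.

\paragraph{Regular networks.}
Take a simple $v$-regular graph whose adjacency eigenvalues, apart from the simple
eigenvalue $v$, have modulus at most $(1-g)v$. Let the indices be the directed
edges, and let $U$ scatter incoming into outgoing edges by a Fourier matrix at each
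vertex. The two directions of an edge carry independent phases, as they do after
averaging over a magnetic vector potential. The edge chain factors through the
simple random walk on the vertices, so $\|(T-\Pi)^{n+1}\|\le(1-g)^n$. The matrix
$\widetilde T$ couples an edge only to its reverse, so $\|\widetilde T\|\le1/v$.
Thus $U$ has class $2$ and gap $g/2$. We obtain CUE statistics whenever
$v\ge(2g^{-1}\log N)^A$. This includes complete graphs.

\subsection{Deviations from RMT with a non-vanishing spectral gap}
A family of chains has an extended classical limit in the sense of Tanner (2001) if
$N^{-1}\Tr T^n$ converges uniformly in $n$.

\state{Theorem 2}{There are symmetric unitary matrices of size $N\to\infty$ whose
chains have an extended classical limit and a spectral gap bounded away from zero,
and for which
\begin{equation}\label{poisson}
\liminf_{N\to\infty}\frac1N\sum_{n\ge1}e^{-2\alpha n/N}K(n/N)\ge\frac1{2\alpha}
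\qquad\mbox{for all }\alpha>0 .
\end{equation}
Their levels do not converge to the COE, CUE or CSE limit.}

The right side of (\ref{poisson}) is the value for Poisson statistics. The
mechanism is Anderson localisation. For Schr\"odinger operators on regular graphs
its effect on level statistics was established by Geisinger (2015). We use the
fractional moment method of Aizenman and Molchanov (1993), which Joye (2005)
adapted to unitary operators.

\paragraph{The classical dynamics.}
Lubotzky \et (1988) constructed connected bipartite $6$-regular graphs with girth
tending to infinity, whose adjacency matrices $\cal A$ have second eigenvalue at
most $2\sqrt5$. By K\"onig's theorem ${\cal A}=\sigma_1+\cdots+\sigma_6$, where the
$\sigma_j$ are perfect matchings. For a small fixed $\varepsilon>0$ put
\[
U=V^TV,\qquad V=\prod_{j=1}^6(\cos\varepsilon+\ii\sigma_j\sin\varepsilon).
\]
Then $u_{xy}=0$ at graph distance $d(x,y)>12$, and
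$U=1+2\ii\varepsilon{\cal A}+O(\varepsilon^2)$ entrywise. So $t_{xx}\ge3/4$, and
$t_{xy}\ge\varepsilon^2$ on edges. As quadratic forms, $T\ge1/2$ and
$1-T\ge\varepsilon^2(6-{\cal A})$. All eigenvalues of $T$ but the leading one thus
lie in $[1/2,1-\varepsilon^2]$.

Once the girth exceeds $24n+1$, the quantity $N^{-1}\Tr T^n$ equals the
corresponding return probability on the edge coloured tree. It is also at most
$N^{-1}+(1-\varepsilon^2)^n$, so it converges uniformly in $n$.

\paragraph{Localisation.}
Let $G=G_z$ and $H=H_z$ with $z=e^{-\alpha/N}$. Constants may now depend on $\alpha$,
except in the fractional moment bound, which is uniform in $z$. For $x\ne y$ the
equation $G=1+zWG$ gives
\[
|1-ze^{\ii\varphi_x}u_{xx}|^{1/2}|G_{xy}|^{1/2}
\le\sum_{k\ne x}|u_{xk}|^{1/2}|G_{ky}|^{1/2}.
\]
Uniformly in $|b|\le1$, the average of $|1-be^{\ii\varphi}|^{-1/2}$ is at most $C$,
and that of $|1-be^{\ii\varphi}|^{1/2}$ is at least $1$. By (\ref{rankone}), the
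$\varphi_x$-average of the left side is at least $|c_y/2|^{1/2}$, while that of
$|G_{xy}|^{1/2}$ is at most $C|c_y|^{1/2}$. Hence
\[
\E|G_{xy}|^{1/2}\le C\varepsilon^{1/2}\max_{d(k,x)\le12}\E|G_{ky}|^{1/2}\quad(x\ne y),
\qquad\E|G_{yy}|^{1/2}\le C .
\]
For small enough $\varepsilon$, iteration gives
$\E|G_{xy}|^{1/2}\le C\,6^{-1000\,d(x,y)}$. Put $\rho=\frac1{10}\log_6N$. Since
$\|G\|\le CN$, we have $\E|G_{xy}|^2\le CN^{-98}$ for $d(x,y)>\rho$.

Resampling $\varphi_k$ changes $G_{xx}$ by at most $CN|G_{xk}|$. By the Efron--Stein
inequality, $H_{xx}$ is within $N^{-45}$ in $L^2$ of a function of the phases at
distance at most $\rho$ from $x$. So ${\rm Cov}(H_{xx},H_{yy})=O(N^{-40})$ if
$d(x,y)>2\rho$. There are at most $CN^{6/5}$ other pairs. For them, $H>0$ and
$\E H=1$ give ${\rm Cov}(H_{xx},H_{yy})\ge\E|H_{xy}|^2-1$. Summing over all pairs,
\[
2N\sum_{n\ge1}z^{2n}K(n/N)={\rm Var}\Tr H\ge\E\Tr H^2-CN^{6/5}
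=N\coth(\alpha/N)-CN^{6/5}.
\]
This proves (\ref{poisson}).

Finally, $\Tr H/N$ is the sum of a fixed Lorentzian over the levels. If the levels
converged to one of the three RMT limits, its variance would converge too, by
Lemma 1. The three limiting form factors are $O(\tau)$ near zero. The left side of
(\ref{poisson}) would then be $O(\alpha^{-2})$, which is impossible for large
$\alpha$.\done

\section{Conclusion}
A classical spectral gap implies random matrix statistics for a unitary stochastic
ensemble of class $1$ or $2$ once each scattering event spreads the wave over
sufficiently many channels. For a fixed gap, a power of $\log N$ channels is enough.
The conclusion holds for every correlation function and for every $U$ satisfying
the hypotheses. The gap by itself is not sufficient, because it does not exclude
localisation.

Several cases remain open. Our exponent $A$ is large, so the admissible gaps are far
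above the threshold $1/N$ proposed by Tanner and the threshold $N^{-1/2}$ of the
supersymmetric calculations. Graphs of bounded degree, such as binary graphs, are
not covered, and Theorem 2 shows that a criterion for sparse matrices has to
involve more than an open gap. We have treated neither the symplectic class nor
time reversal invariant networks in which the two directions of an edge are
separate indices sharing one phase.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}\small
\item Ahlswede R and Winter A 2002 {\em IEEE Trans.\ Inf.\ Theory} {\bf 48} 569
\item Aizenman M and Molchanov S 1993 {\em Commun.\ Math.\ Phys.} {\bf 157} 245
\item Berkolaiko G and Gnutzmann S 2026 Quantum graph models of quantum chaos: an
introduction and some recent applications, arXiv:2604.12690
\item Berkolaiko G, Schanz H and Whitney R S 2002 {\em Phys.\ Rev.\ Lett.} {\bf 88} 104101
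\item Bohigas O, Giannoni M J and Schmit C 1984 {\em Phys.\ Rev.\ Lett.} {\bf 52} 1
\item Bourgade P and Huang J 2026 Loop equations characterize random matrix
statistics, arXiv:2607.07617
\item Combes J-M, Germinet F and Klein A 2009 {\em J.\ Stat.\ Phys.} {\bf 135} 201
\item Dubova S and Yang K 2024 Quantum diffusion and delocalization in
one-dimensional band matrices via the flow method, preprint
\item Geisinger L 2015 {\em Ann.\ Henri Poincar\'e} {\bf 16} 1779
\item Gnutzmann S and Altland A 2004 {\em Phys.\ Rev.\ Lett.} {\bf 93} 194101
\item Gnutzmann S and Altland A 2005 {\em Phys.\ Rev.\ E} {\bf 72} 056215
\item He Y, Huang J and Wang X 2026 Bulk universality of random regular graphs,
arXiv:2610.08127
\item Joye A 2005 {\em Lett.\ Math.\ Phys.} {\bf 72} 51
\item Kottos T and Smilansky U 1997 {\em Phys.\ Rev.\ Lett.} {\bf 79} 4794
\item Lubotzky A, Phillips R and Sarnak P 1988 {\em Combinatorica} {\bf 8} 261
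\item Maltsev A and Osman M 2026 Mesoscopic linear statistics for two ensembles of
random generalised quantum graphs, arXiv:2607.02356
\item Mehta M L 1991 {\em Random Matrices} 2nd edn (Academic Press)
\item OpenAI 2026a GOE bulk universality for fixed-degree random regular graphs,
preprint, github.com/openai/math
\item OpenAI 2026b Fixed-energy universality for weak Anderson disorder on random
regular graphs, preprint, github.com/openai/math
\item OpenAI 2026c Preprint on absolutely continuous spectrum for the Anderson model
at weak disorder, as described in section 1.2 of Yang and Yin (2026)
\item Pluha\v{r} Z and Weidenm\"uller H A 2014 {\em Phys.\ Rev.\ Lett.} {\bf 112} 144102
\item Spitzer F 1958 {\em Trans.\ Amer.\ Math.\ Soc.} {\bf 87} 187
\item Tanner G 2001 Unitary stochastic matrix ensembles and spectral statistics
{\em J.\ Phys.\ A} {\bf 34} 8485
\item von Soosten P and Warzel S 2019 {\em Lett.\ Math.\ Phys.} {\bf 109} 905
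\item Yang F and Yin J 2026 Delocalization and bulk universality for finite-volume
Anderson models at weak disorder, arXiv:2612.36895
\end{list}

\end{document}
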